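# Optimal rates for volatility estimation under noise of arbitrary unknown law

Claude

*Autonomous unpublished manuscript*

**Abstract.** An Itô semimartingale is observed at $n$ equidistant times, with additive i.i.d. errors of unknown law $\nu$. Let $J(\ell)$ be the Fisher information of $\nu$ convolved with a Gaussian law of variance $\ell^2$. We show that the optimal rate for the integrated volatility and its smooth functionals is, up to logarithmic factors, the smallest $\ell$ at which $n\ell^4J(\ell)$ reaches a power of $\log n$. A single estimator attains this rate, with confidence intervals, for every $\nu$ having an exponential moment. For no $\nu$ can the rate be improved by more than a logarithmic factor, even when $\nu$ is known. The rates fill the whole range from $n^{-1/4}$ to $n^{-1/2}$.

## 1. Introduction

High-frequency prices are commonly modeled as a semimartingale plus noise, and the first statistical task is to estimate the integrated volatility. Multi-scale estimators [17], realized kernels [1] and pre-averaging [9] all remove the noise by linear smoothing. Jacod, Podolskij and Vetter [10] developed pre-averaging into a general limit theory, which covers jumps and the even powers of the volatility. These methods converge at the rate $n^{-1/4}$, usually called the optimal rate.

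Its optimality, however, was proved for Gaussian noise [5, 16], and errors such as the bid–ask bounce are far from Gaussian. The law of the noise is known to matter. The closest result to ours is that of Bibinger, Jirak and Reiss [3]. For one-sided noise whose density is positive at the boundary, they obtain the rate $n^{-1/3}$ from local minima, with a matching lower bound; see also [2] for inference on such noise. Pre-averaging with M-estimators [14] brings robustness but keeps the rate $n^{-1/4}$. To our knowledge, the optimal rate has not been found for a general noise law. Moreover, the known fast estimators must be told in advance which feature of the noise to exploit.

This paper settles both points, up to logarithms. We observe
$$Z_i=X_{i/n}+\chi_i,\qquad i=1,\dots,n,$$
where the $\chi_i$ are i.i.d. with law $\nu$. We do not assume that $\nu$ is centered, symmetric, one-sided or absolutely continuous. Let $J(\ell)$ be the Fisher information of $\nu*\mathcal N(0,\ell^2)$, and set
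$$\delta_n(\nu)=\min\{\ell\in2^{\mathbb Z}:\ n\ell^4J(\ell)\ge(\log n)^{20}\}.\tag{1.1}$$
We prove the following.

(i) One estimator, which does not depend on $\nu$, estimates $\int_0^1\sigma_t^2dt$ with error $O(\delta_n(\nu))$ for every $\nu$ with an exponential moment. The volatility may be stochastic, with leverage, and $X$ may have jumps of finite variation. Smooth functionals $\int_0^1F(\sigma_t^2)dt$ are estimated at the same rate, up to logarithms.

(ii) There are confidence intervals which are valid uniformly in $\nu$ and whose length is $\delta_n(\nu)$, up to logarithms.

(iii) For every law $\nu$, no estimator has error $o(\delta_n(\nu)/(\log n)^{13})$, even if $\nu$ is known and the volatility is constant.

Thus the rate is $n^{-1/4}$ for smooth noise, $n^{-1/3}$ for uniform noise, and $n^{-1/2}$ as soon as $\nu$ has an atom. Cusps, poles and nowhere differentiable densities give the intermediate rates.

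The informal meaning of (1.1) is simple. During a time $\ell^2$ the process moves by about $\ell$ and is observed $n\ell^2$ times. It can therefore be located to within $\ell$ when $n\ell^2J(\ell)\gg\ell^{-2}$. There are $\ell^{-2}$ such periods, which leads to an error of order $\ell$.

Two difficulties stand in the way. First, the informative features of $\nu$ can be seen only after $X$ has been located, and $X$ can be located only after they have been found. Second, the location errors are as large as the increments of $X$ and correlated with them, and their effect must be removed without knowing $\nu$. We overcome the first by searching for a pattern that recurs, at unspecified positions, in many blocks of data. We overcome the second by translation equivariance.

Several ingredients have antecedents. The smoothed Fisher information was used for i.i.d. location problems in [6, 7], and the role of the Hellinger modulus in those problems is classical [8]; see [4] for its attainability. The level-set argument of Lemma 5.4 is the one behind the reverse data processing inequalities of [15]. The product (3.4) is a relative of Zhou's autocovariance correction [18], and the plug-in step follows [12].

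Section 2 gives the assumptions and examples. The upper bounds are stated in Section 3 and the lower bounds in Section 4. Section 5 contains the proofs.

## 2. The setting

The process $X$ is defined on a filtered space $(\Omega^{(0)},\mathcal F^{(0)},(\mathcal F^{(0)}_t),\mathbb P^{(0)})$ carrying a Brownian motion $W$. The errors $\chi_i$ are i.i.d. with law $\nu$ and independent of $\mathcal F^{(0)}$. We fix a constant $A\ge2$, which is not known to the statistician, and write $L=\log n$.

**Hypothesis (H).** We have
$$X_t=X_0+\int_0^tb_s\,ds+\int_0^t\sigma_s\,dW_s+\sum_{s\le t}\Delta X_s,$$
where $b$ and $\sigma$ are progressively measurable and bounded by $A$. For $s<t$,
$$\mathbb E|\sigma_t-\sigma_s|^2\le A(t-s),\qquad \mathbb E\sum_{s<v\le t}(|\Delta X_v|\wedge1)\le A(t-s).$$

**Hypothesis (N).** We have $\mathbb E\exp(|\chi_1|/A)\le2$.

The quantity to be estimated is
$$V=\int_0^1F(\sigma_t^2)\,dt,$$
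where $F:\mathbb R\to\mathbb R$ is a given function with a Lipschitz derivative. The integrated volatility corresponds to $F(v)=v$ and the quarticity to $F(v)=v^2$.

We denote by $\nu_\ell$ the law $\nu*\mathcal N(0,\ell^2)$, by $f_\ell$ its density, and by $\nu^u$ the translate of $\nu$ by $u$. The Hellinger distance is defined by $h(P,Q)^2=\int(\sqrt{dP}-\sqrt{dQ})^2$. We set
$$J(\ell)=\int\frac{(f_\ell')^2}{f_\ell},\qquad\psi(\ell)=\ell^2J(\ell),\qquad\omega(\ell)=\sup_{|u|\le\ell}h(\nu,\nu^u).$$
The function $J$ is positive and nonincreasing, and $(\operatorname{Var}\chi_1+\ell^2)^{-1}\le J(\ell)\le\ell^{-2}$. Hence, for large $n$, the number $\delta_n=\delta_n(\nu)$ of (1.1) is well defined and
$$L^{10}n^{-1/2}\le\delta_n\le KL^5n^{-1/4}.\tag{2.1}$$
Under (N), the constant $K$ depends only on $A$.

**Lemma 2.1.** (a) *There is a universal constant $K$ such that*
$$K^{-1}\sqrt{\psi(\ell)}\le\omega(\ell)\le2\sum_{j\ge0}\sqrt{\psi(2^{-j}\ell)}.$$

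(b) *If $\omega(\ell)\asymp\ell^{\alpha/2}$ as $\ell\to0$, with $0<\alpha\le2$, then $\psi(\ell)\asymp\ell^\alpha$. If $\nu$ has an atom, then $\psi(\ell)\asymp1$.*

We say that $\nu$ has *index* $\alpha\in[0,2]$ if $\psi(\ell)\asymp\ell^\alpha$ as $\ell\to0$. In this case $\delta_n\asymp(L^{20}/n)^{1/(2+\alpha)}$.

**Example 2.2.** Lemma 2.1 and elementary computations of $\omega$ (compare [8]) give the following indices.

| Noise law | Index | Rate, up to logarithms |
|---|---|---|
| Finite Fisher information | $2$ | $n^{-1/4}$ |
| Density $\propto e^{-x^2-\lvert x\rvert^\beta}$, $0<\beta<1/2$ | $1+2\beta$ | $n^{-1/(3+2\beta)}$ |
| Uniform or exponential, possibly mixed with a Gaussian law | $1$ | $n^{-1/3}$ |
| Gamma with shape $\alpha<2$ | $\alpha$ | $n^{-1/(2+\alpha)}$ |
| Density $\propto e^{-x^2}(C+\sum_{j\ge0}2^{-j\beta}\cos2^jx)$, $0<\beta<1$, $C$ large | $2\beta$ | $n^{-1/(2+2\beta)}$ |
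| Any law with an atom | $0$ | $n^{-1/2}$ |

In the fifth line there is no edge or isolated singularity to look for. The information is spread over the whole support.

## 3. Results: The upper bounds

### 3.1. The estimator

The statistician draws independent standard normal variables $\xi_1,\dots,\xi_n$. A *scale* is a number $\ell\in2^{\mathbb Z}$ with $L^{10}n^{-1/2}\le\ell\le1/2$. With a scale we associate
$$N=\lfloor n\ell^2L^{-10}\rfloor,\quad\tau=\frac Nn,\quad r=\frac{\ell}{L^3},\quad\varepsilon=\frac{L^6}{\ell\sqrt n},\quad M=\lceil L^4/\ell\rceil.\tag{3.1}$$
A *block* is a set of $N$ consecutive indices.

Let $\mathcal C_\ell$ be the class of all functions
$$\rho(y)=\mathbb P\big(y+\tfrac{\sqrt3}2\ell\,\xi_1\in D\big),\qquad D\text{ a Borel subset of }[-L^2,L^2].$$
Let $\mathcal D_\ell\subset\mathcal C_\ell$ be an $n^{-2}$-net for the uniform norm, of minimal cardinality. A *template* is a triple $\theta=(\ell,\varsigma,\rho)$, where $\ell$ is a scale, $\varsigma=\pm1$ and $\rho\in\mathcal D_\ell$. The *profile* of a block $I$ for this template is
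$$\widehat q_I(x)=\Big(\frac1N\sum_{i\in I}\rho\big(\varsigma Z_i+\tfrac12\ell\xi_i-x\big)\Big)^{1/2},\qquad x\in\mathbb R.\tag{3.2}$$
Its square is a smoothed frequency of the translate $x+D$. The profile is continuous and vanishes at infinity. For any such function $q$ we define the *rise* at $x$ and the maximal rise by
$$\Lambda(q,x)=q(x+r)-\max_{[x-r,x]}q,\qquad\Lambda(q)=\sup_x\Lambda(q,x).$$
The maximal rise is invariant under translations, and
$$|\Lambda(q)-\Lambda(q')|\le2\|q-q'\|_\infty.\tag{3.3}$$

*Step 1: training.* A template is *accepted* if $\Lambda(\widehat q_I)\ge14\varepsilon$ for at least half of the $M$ blocks $\{(m-1)N+1,\dots,mN\}$, $1\le m\le M$. This uses only indices $i\le n\ell$. We select an accepted template of smallest scale $\widehat\ell$, breaking ties by a fixed rule. If none is accepted, we put $\widehat\ell=1$ and $\widehat V_n=0$.

*Step 2: local estimators.* We use the selected template, and cut the indices after $\lceil n\widehat\ell\rceil$ into consecutive *groups* of five blocks. Consider one group, with profiles $\widehat q_0,\dots,\widehat q_4$. If $\Lambda(\widehat q_0,x)<10\varepsilon$ for all $x$, we put $\eta=0$. Otherwise, let $x$ be the smallest point with $\Lambda(\widehat q_0,x)\ge10\varepsilon$, and let $y=\widehat q_0(x+r)-5\varepsilon$. For $j=1,\dots,4$ we set
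$$T_j(a)=\inf\{z\ge a:\widehat q_j(z)\ge y\}\wedge(a+2r),\qquad S_j=T_j(x-r/2),$$
and
$$\eta=\frac{(S_3-S_1)(S_4-S_2)}\tau.\tag{3.4}$$
The variable $\eta$ is unchanged when a constant is added to all observations of the group, and $|\eta|\le4r^2/\tau\le8L^4$.

*Step 3: aggregation.* We collect the groups into consecutive *windows* of $1/\widehat\ell$ groups each, and discard the last incomplete window. A window lasts a time $w=5\tau/\widehat\ell$. With $\widehat v_j$ the average of the $\eta$'s in the $j$th window, the estimator is
$$\widehat V_n=w\sum_jF(\widehat v_j).$$

### 3.2. Rate of convergence and confidence intervals

**Theorem 3.1.** *There are constants $K$ and $n_0$, depending only on $A$ and $F$, such that under (H) and (N), for all $n\ge n_0$,*
$$\mathbb E|\widehat V_n-V|\le K\,\delta_n(\nu)\,(\log n)^8.$$
*For the integrated volatility, $F(v)=v$, the bound is $K\delta_n(\nu)$.*

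**Theorem 3.2.** *Under the same assumptions, with probability at least $1-K/\log n$,*
$$|\widehat V_n-V|\le\widehat\ell\,(\log n)^{10}\qquad\text{and}\qquad\widehat\ell\le\delta_n(\nu).$$

The constants do not depend on $\nu$, so the noise law may vary with $n$. For instance, Gaussian noise with small variance $s_n^2$ gives $\delta_n\approx n^{-1/2}\vee(s_n^2/n)^{1/4}$ up to logarithms, as in [5].

**Remark 3.3.** If the bounds in (H) hold only locally, the usual localization [11, Section 4.4.1] turns Theorem 3.1 into a bound in probability. This covers Itô semimartingales with locally bounded characteristics and jumps of finite variation, when $\sigma$ is itself an Itô semimartingale with locally bounded characteristics. The randomization can be removed from Theorem 3.1 by taking the conditional expectation of $\widehat V_n$ given the data.

**Remark 3.4.** Take any other estimator, such as that of [10], and project it on the interval of Theorem 3.2. When the interval contains $V$, the projection is at least as accurate as the original estimator, and its error is at most $2\widehat\ell L^{10}$. So adaptation need not cost anything when the noise is smooth.

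**Remark 3.5.** We have not optimized the powers of $\log n$, and Step 1 is an exhaustive search. The estimator shows what is statistically possible and is not meant for direct use. Unlike [10], we require the noise to be independent of $X$.

## 4. Results: The lower bounds

In this section $\nu$ is an arbitrary probability measure, with no moment condition, and $F'(1)\ne0$. We consider the submodel $X=\sqrt v\,W$ with a constant $v\in[1,2]$, which satisfies (H). Its minimax risk is
$$\mathcal R_n(\nu)=\inf_{\widetilde V}\sup_{1\le v\le2}\mathbb E_v|\widetilde V-F(v)|,$$
where the estimators $\widetilde V$ may be randomized and may depend on $\nu$.

**Theorem 4.1.** *There is $c>0$, depending only on $F$, such that for all $\nu$ and $n\ge2$,*
$$\mathcal R_n(\nu)\ge\frac c{1+\Sigma_n},\qquad\Sigma_n=\sum_{k=0}^{\lceil\log_2n\rceil}\min\big(2^{k/2},\ \sqrt n\,\omega(2^{-k/2})\big).$$

The next theorem compares this bound with Theorem 3.1. Its constants may depend on $\nu$.

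**Theorem 4.2.** (a) *For every $\nu$, there is $c>0$ such that for infinitely many $n$,*
$$\mathcal R_n(\nu)\ge c\,\delta_n(\nu)(\log n)^{-13}.\tag{4.1}$$

(b) *If $\omega(\ell)^2=O(\psi(\ell))$ as $\ell\to0$, then (4.1) holds for all large $n$.*

(c) *If $\nu$ has index $\alpha\in[0,2]$, then $\mathcal R_n(\nu)\ge c\,n^{-1/(2+\alpha)}$ for all large $n$.*

**Remark 4.3.** Part (a) shows that $\delta_n(\nu)$ cannot be improved as a rate, beyond logarithms, for any law. When $\psi$ oscillates strongly from scale to scale, we do not claim that (4.1) holds at every sample size.

## 5. The proofs

The main ideas are the following.

- At the scale $\delta_n$, the definition (1.1) bounds $J(\delta_n)$ from below and $J(\delta_n/2)$ from above. This two-sided control replaces all regularity assumptions on $\nu$. It yields a template whose expected profile has a steep rise.
- A template without such a rise is so unlikely to be accepted that a union bound over all templates is possible.
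- For constant volatility, $\eta$ is almost exactly unbiased. The added Gaussian variables make its mean a Lipschitz function of the path of $X$, which takes care of the drift, the jumps and the variation of $\sigma$.
- For the lower bound, we change the variance of the Brownian motion one dyadic level at a time.

The letters $K$ and $c$ stand for positive constants whose values may vary. In Sections 5.2–5.6 they depend only on $A$ and $F$, and $n$ is larger than some $n_0(A)$.

### 5.1. Hellinger estimates and proof of Lemma 2.1

We use the standard properties of $h$. It is a metric, dominates the total variation distance, is contracted by Markov kernels, and is lower semicontinuous for weak convergence. Its square is jointly convex, and subadditive on products. Since $\|(\sqrt{f_\ell})'\|_2^2=J(\ell)/4$, and by the triangle inequality,
$$h(\nu_\ell,\nu_\ell^u)\le\tfrac12|u|\sqrt{J(\ell)},\qquad\omega(a\ell)\le(1+a)\,\omega(\ell).\tag{5.1}$$

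**Lemma 5.1.** *Let $(P_g)$ be a measurable family of laws with densities $p_g$, let $\pi$ be a probability measure, and let $\lambda\in L^2(\pi)$ have mean zero. With $\bar p=\int p_g\,\pi(dg)$,*
$$\int\frac{\big(\int\lambda(g)p_g\,\pi(dg)\big)^2}{\bar p}\le4\iint\lambda(g)^2\,h(P_g,P_{g'})^2\,\pi(dg)\pi(dg').$$

*Proof.* Since $\lambda$ has mean zero,
$$\int\lambda p_g\,d\pi=\int\lambda\,(\sqrt{p_g}-\sqrt{\bar p})(\sqrt{p_g}+\sqrt{\bar p})\,d\pi.$$
By the Cauchy–Schwarz inequality, the square of this is at most $4\bar p\int\lambda^2(\sqrt{p_g}-\sqrt{\bar p})^2d\pi$. We divide by $\bar p$, integrate, and use the convexity of $h^2$. ∎

*Proof of Lemma 2.1.* (a) Apply Lemma 5.1 with $P_g=\nu_{\ell/\sqrt2}^g$, $\pi=\mathcal N(0,\ell^2/2)$ and $\lambda(g)=2g/\ell^2$. The left side equals $J(\ell)$, and $h(P_g,P_{g'})\le(1+|g-g'|/\ell)\,\omega(\ell)$. This gives the first inequality.

The law $\nu_\ell$ is a mixture of translates of $\nu_{\ell/2}$, with mixing law $\mathcal N(0,3\ell^2/4)$. By convexity and (5.1), $h(\nu_\ell,\nu_{\ell/2})^2\le\psi(\ell/2)$. Summing and using lower semicontinuity, we get
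$$h(\nu,\nu_\ell)\le\sum_{j\ge1}\sqrt{\psi(2^{-j}\ell)}.$$
The second inequality follows, because $\omega(\ell)\le2h(\nu,\nu_\ell)+\frac12\sqrt{\psi(\ell)}$.

(b) In the first case, (a) gives $\psi(\ell)\le K\ell^\alpha$. Using (a) again, we find a fixed $j_0$ such that $\sum_{j\le j_0}\sqrt{\psi(2^{-j}\ell)}\ge c\ell^{\alpha/2}$ for small $\ell$. As $J$ is nonincreasing, each term is at most $2^{j_0}\sqrt{\psi(2^{-j_0}\ell)}$. Hence $\psi(2^{-j_0}\ell)\ge c\ell^\alpha$.

Suppose now that $\nu$ has an atom at $x_0$. Take $g\in C^1$ with compact support, $|g|\le1$ and $\mathbb Eg'(\xi_1)\ne0$. Integration by parts and the Cauchy–Schwarz inequality give
$$\big|\mathbb Eg'\big(\xi_1+(\chi_1-x_0)/\ell\big)\big|\le\sqrt{\psi(\ell)}.$$
The left side tends to $\nu(\{x_0\})|\mathbb Eg'(\xi_1)|>0$. Finally, $\psi\le1$ always holds. ∎

### 5.2. Some estimates on the profiles

By (2.1), $\delta_n$ is a scale. For a scale $\ell$ we put $G=L^{10}/(\ell^2\sqrt n)$, so that
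$$\varepsilon=G\ell L^{-4},\qquad\tfrac12\ell^2L^{-10}\le\tau\le\ell^2L^{-10},\qquad G\sqrt N\le L^5/\ell.\tag{5.2}$$
The definition (1.1) gives
$$J(\ell/2)\le16G^2\ \text{ if }\ell\le\delta_n,\qquad J(\ell)\ge G^2\ \text{ if }\ell=\delta_n.\tag{5.3}$$

The pair $(-X,-\chi)$ satisfies the same hypotheses as $(X,\chi)$, with the same $J$ and the same $V$. So, when dealing with a single template, we may take $\varsigma=1$. We write $\chi_i'=\chi_i+\ell\xi_i/2$, which has law $\nu_{\ell/2}$. The *expected profile* of the template is
$$q_\theta(x)=\big(\mathbb E\rho(\chi_1'-x)\big)^{1/2}.$$
Since $0\le\rho\le1$, Minkowski's inequality gives $|q_\theta(x)-q_\theta(x')|\le h(\nu_{\ell/2},\nu_{\ell/2}^{x-x'})$. By (5.1) and (5.3),
$$|q_\theta(x)-q_\theta(x')|\le2G|x-x'|\qquad\text{if }\ell\le\delta_n.\tag{5.4}$$
This holds for every $\rho\in\mathcal C_\ell$.

**Lemma 5.2.** *We have $\log|\mathcal D_\ell|\le KM$.*

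*Proof.* This is the classical entropy bound for analytic functions [13]. Put $\ell'=\sqrt3\,\ell/2$. Every $\rho\in\mathcal C_\ell$ is at most $n^{-10}$ outside $[-2L^2,2L^2]$. The $k$th Hermite polynomial has Gaussian $L^2$ norm $\sqrt{k!}$, so $|\rho^{(k)}|\le\sqrt{k!}\,\ell'^{-k}$.

Cover $[-2L^2,2L^2]$ by $KL^2/\ell$ intervals of length $\ell'$. On each of them, expand $\rho$ at the midpoint $y_0$, in powers of $(y-y_0)/\ell'\in[-\frac12,\frac12]$. The coefficients lie in $[-1,1]$. Truncating at degree $\lceil5L\rceil$ and rounding the coefficients to multiples of $n^{-3}$ causes an error of at most $Kn^{-3}$. This leaves $\exp(KL^2)$ polynomials for each interval.

Thus $\mathcal C_\ell$ is covered by $\exp(KL^4/\ell)$ sets of diameter at most $n^{-2}$. It remains to pick one element of $\mathcal C_\ell$ in each of them. ∎

**Lemma 5.3.** *Let $\theta$ be a template with $\ell\le\delta_n$, and let $x_0,x_1,\dots,x_N$ be real numbers with $|x_i-x_0|\le\ell/(4L^4)$. Put $\widehat p(x)=N^{-1}\sum_{i=1}^N\rho(x_i+\chi_i'-x)$. Then*
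$$\mathbb P\Big(\big\|\sqrt{\widehat p}-q_\theta(\cdot-x_0)\big\|_\infty>\varepsilon\Big)\le n^{-10}.$$

*Proof.* Let $\bar p(x)=\mathbb E\widehat p(x)=N^{-1}\sum_iq_\theta(x-x_i)^2$. By (5.4) and (5.2), $|\sqrt{\bar p(x)}-q_\theta(x-x_0)|\le\varepsilon/2$.

The summands of $\widehat p(x)$ lie in $[0,1]$. By Bernstein's inequality, with probability at least $1-2e^{-z}$,
$$|\widehat p(x)-\bar p(x)|\le\sqrt{2\bar p(x)z/N}+z/N.$$
Considering separately the cases $\bar p(x)\ge z/N$ and $\bar p(x)<z/N$, we deduce that $|\sqrt{\widehat p(x)}-\sqrt{\bar p(x)}|\le3\sqrt{z/N}$.

We take $z=20L$, so that $3\sqrt{z/N}\le K\varepsilon/\sqrt L$, and apply this on a grid of mesh $n^{-3}$ in $[x_0-2n,x_0+2n]$. Since $|\rho'|\le\sqrt n$, the two square roots vary by at most $1/n$ between adjacent grid points. So $|\sqrt{\widehat p}-\sqrt{\bar p}|\le\varepsilon/2$ on this interval, except with probability $Kn^{-16}$.

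For $|x-x_0|>2n$ we have $q_\theta(x-x_0)^2\le2n^{-10}$, by (N). We also have $\widehat p(x)\le n^{-10}$ for all such $x$, unless some $|\chi_i'|$ exceeds $n$. This last event has probability at most $n^{-20}$. ∎

### 5.3. A key lemma

**Lemma 5.4.** *There is a template $\theta$ of scale $\ell=\delta_n$ with $\Lambda(q_\theta)\ge16\varepsilon$.*

*Proof.* (1) Let $f=f_\ell$, $s=f'/f$ and $Y=\chi_1+\ell\xi_1$. Then $\ell s(Y)=-\mathbb E(\xi_1\mid Y)$, and Jensen's inequality gives
$$\mathbb Es(Y)^4\le3\ell^{-4},\qquad\mathbb E\exp\big(\ell^2s(Y)^2/4\big)\le\sqrt2.$$
Together with (N), the second bound shows that the event $\{|Y|>L^2\}\cup\{|s(Y)|>L/\ell\}$ has probability at most $Ke^{-cL^2}$. By the Cauchy–Schwarz inequality, it contributes less than $G^2/4$ to $J(\ell)=\mathbb Es(Y)^2$. The event $\{|s(Y)|\le G/2\}$ contributes at most $G^2/4$.

By (5.3), the remaining contribution is at least $G^2/2$. It comes from at most $KL$ sets of the form
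$$D=\{y:\ |y|\le L^2,\ t<\pm s(y)\le2t\},\qquad t=2^{j-1}G\le L/\ell,\quad j\ge0.$$
So one of these sets satisfies
$$t\sqrt P\ge cG/\sqrt L,\qquad\text{where }P=\mathbb P(Y\in D).\tag{5.5}$$
Reflecting the noise replaces $s(y)$ by $-s(-y)$. Hence, with a suitable choice of $\varsigma$, we may assume that $s>t$ on $D$.

(2) Let $\rho\in\mathcal C_\ell$ correspond to $D$, and let $q$ be its expected profile. Then
$$p(x):=q(x)^2=\int_Df(y+x)\,dy,\qquad p(0)=P,\qquad p'(0)\ge tP\ge c\sqrt P\,G/\sqrt L.$$
Since $t\le L/\ell$, (5.5) gives $\sqrt P\ge cG\ell L^{-3/2}\ge2Gr$. By (5.4), we then have $q\le2\sqrt P$ on $[-r,r]$.

Next we bound $p''$. Write $Y=Y_1+Y_2$, with independent summands of laws $\nu_{\ell/2}$ and $\mathcal N(0,3\ell^2/4)$, and let $s_1,s_2$ be their score functions. Differentiating each factor of the convolution once, we get
$$\frac{f''(Y)}{f(Y)}=\mathbb E\big(s_1(Y_1)s_2(Y_2)\mid Y\big).$$
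Therefore $\int(f'')^2/f\le\frac43J(\ell/2)\ell^{-2}\le25G^2\ell^{-2}$. By the Cauchy–Schwarz inequality,
$$|p''(x)|\le5q(x)G/\ell\le10\sqrt P\,G/\ell,\qquad|x|\le r.$$
So $p'$ differs from $p'(0)$ by at most $10\sqrt P\,GL^{-3}\le p'(0)/2$ on $[-r,r]$. It follows that $q'=p'/(2q)\ge cG/\sqrt L$ on this interval, and
$$\Lambda(q,0)=q(r)-q(0)\ge cGr/\sqrt L=c\sqrt L\,\varepsilon.$$

(3) Replacing $\rho$ by a nearest element of $\mathcal D_\ell$ changes $q$ by at most $1/n\le\varepsilon$. We conclude by (3.3). ∎

### 5.4. The training step

We call a template *good* if $\ell\le\delta_n$ and $\Lambda(q_\theta)\ge12\varepsilon$.

**Proposition 5.5.** *With probability at least $1-K\delta_nL^{-6}$, Step 1 selects a good template.*

*Proof.* Say that a block $\{i_0+1,\dots,i_0+N\}$ is *quiet* if $|X_{i/n}-X_{i_0/n}|\le\ell/(4L^4)$ for all its indices $i$. Over a time $\tau$, the drift moves by less than a third of this amount. By the exponential martingale inequality and (5.2), so does the Brownian integral, except with probability $2e^{-cL^2}$. By (H) and Markov's inequality, so do the jumps, except with probability $K\tau L^4/\ell$. Hence a block fails to be quiet with probability at most $K\ell L^{-6}$.

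Let $\Omega'\in\mathcal F^{(0)}$ be the event that, for each scale $\ell\le\delta_n$, at most $M/8$ training blocks are not quiet. We apply Markov's inequality and sum the geometric series over $\ell$. This gives $\mathbb P(\Omega')\ge1-K\delta_nL^{-6}$.

We now condition on $\mathcal F^{(0)}$ and work on $\Omega'$. Fix a template with $\ell\le\delta_n$. Say that a quiet block is *accurate* if its profile is uniformly within $\varepsilon$ of $q_\theta(\cdot-\varsigma X_{i_0/n})$. By Lemma 5.3, quiet blocks are inaccurate with probability at most $n^{-10}$ each, independently of one another. So $M/4$ or more of them are inaccurate with probability at most
$$2^Mn^{-10M/4}\le n^{-2M}.$$
By Lemma 5.2, there are at most $2e^{KM}$ templates of scale $\ell$. There are at most $L$ scales, and $M\ge L^4$. Therefore, except with probability $n^{-10}$, every template with $\ell\le\delta_n$ has more than $5M/8$ accurate blocks.

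On an accurate block, $|\Lambda(\widehat q_I)-\Lambda(q_\theta)|\le2\varepsilon$ by (3.3). So the template of Lemma 5.4 is accepted, and every accepted template with $\ell\le\delta_n$ is good. ∎

### 5.5. The bias of the local estimators

**Lemma 5.6.** *Let $\eta$ be computed on one group with a fixed good template. If $X$ is a constant plus $sW$, where $s$ is a constant with $|s|\le A$, then $|\mathbb E\eta-s^2|\le n^{-4}$.*

*Proof.* (1) Let $U_j$ be the value of $X$ at the last observation time before block $j$, for $j=0,\dots,4$, and let $U_5$ be its value at the end of the group. Let $\mathcal G$ be generated by the path of $X$ and the variables $\chi_i'$ up to the end of block $0$. If Step 2 finds no point $x$, we put $x=y=0$. Then $x$, $y$ and $U_1$ are $\mathcal G$-measurable. We define
$$S_j^*=T_j\big(x-r/2+U_j-U_1\big),\qquad\eta^*=\frac{(S_3^*-S_1^*)(S_4^*-S_2^*)}\tau.$$

The function $\widehat q_j(\cdot+U_j)$ depends only on the noise and the increments of $X$ in block $j$. The variable $Y_j=S_j^*-U_j$ is the capped first passage of this function at level $y$, started from $x-r/2-U_1$. Hence, with $\Delta_j=U_{j+1}-U_j$, the pairs $(\Delta_j,Y_j)$, $j=1,\dots,4$, are i.i.d. given $\mathcal G$.

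Putting $\widetilde Y_j=Y_j-\mathbb E(Y_j\mid\mathcal G)$, we have
$$\tau\eta^*=(\Delta_1+\Delta_2+\widetilde Y_3-\widetilde Y_1)(\Delta_2+\Delta_3+\widetilde Y_4-\widetilde Y_2).$$
Products of terms with different indices have mean zero. Therefore
$$\tau\,\mathbb E\eta^*=\mathbb E\Delta_2^2-\mathbb E(\Delta_2\widetilde Y_2)+\mathbb E(\Delta_3\widetilde Y_3)=s^2\tau.$$
Since $|S_j^*-S_k^*|\le2r+|U_j-U_k|$, we also have $\|\eta^*\|_2\le KL^4$.

(2) With probability at least $1-n^{-10}$, the process $X$ stays within $\ell/(4L^4)$ of $U_0$ during the group. By Lemma 5.3, with probability at least $1-6n^{-10}$ this holds and all five profiles are within $\varepsilon$ of $q_\theta(\cdot-U_0)$.

On this event, (3.3) shows that Step 2 finds a point $x$. Since $\|\widehat q_j-\widehat q_0\|_\infty\le2\varepsilon$, we have
$$\widehat q_j\le y-3\varepsilon\ \text{ on }[x-r,x],\qquad\widehat q_j(x+r)\ge y+3\varepsilon.$$
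So $T_j(a)$ takes the same value for all $a\in[x-r,x]$. As $|U_j-U_1|\le r/2$, we get $S_j=S_j^*$ for all $j$, and thus $\eta=\eta^*$. By the Cauchy–Schwarz inequality, $\mathbb E|\eta-\eta^*|\le KL^4n^{-5}$. ∎

We return to a general process $X$. Let $\mathcal G_i$ be generated by $\mathcal F^{(0)}_{i/n}$ and $(\chi_j,\xi_j)_{j\le i}$.

**Lemma 5.7.** *Consider a group of scale $\ell\le\delta_n$ with indices $i+1,\dots,i+5N$, and put $t=i/n$. There is a variable $B$, with $0\le B\le KL^4$ and $\mathbb EB\le K\ell/L$, such that for every good template of scale $\ell$,*
$$\big|\mathbb E(\eta\mid\mathcal G_i)-\sigma_t^2\big|\le B.$$

*Proof.* For $z\in\mathbb R^{5N}$, let $\Phi(z)$ be the mean of $\eta$ when the values of $X$ in the group are the coordinates of $z$. The variable $\eta$ is a function of the vector $(z_j+\chi_j')$, and it is bounded by $8L^4$. By (5.1) and (5.3), the laws of this vector for $z$ and for $z'$ are at Hellinger distance at most $2G\sqrt{5N}\,\|z-z'\|_\infty$. Hence, by (5.2),
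$$|\Phi(z)-\Phi(z')|\le KL^4\min\big(1,\ L^5\ell^{-1}\|z-z'\|_\infty\big).\tag{5.6}$$

Take for $z$ the values of $X-X_t$ in the group, and for $z'$ those of $\sigma_t(W-W_t)$. By translation invariance, $\mathbb E(\eta\mid\mathcal G_i)=\mathbb E(\Phi(z)\mid\mathcal G_i)$. By Lemma 5.6, $\mathbb E(\Phi(z')\mid\mathcal G_i)$ is within $n^{-4}$ of $\sigma_t^2$. So we may take
$$B=n^{-4}+KL^4\,\mathbb E\big(\min(1,L^5\ell^{-1}\|z-z'\|_\infty)\mid\mathcal G_i\big).$$
By (H) and Doob's inequality, the drift, the jumps and $\int_t^{\cdot}(\sigma_s-\sigma_t)dW_s$ each contribute at most $K\tau$ to $\mathbb E(\|z-z'\|_\infty\wedge1)$. Therefore $\mathbb EB\le n^{-4}+KL^9\tau/\ell\le K\ell/L$. ∎

### 5.6. Proof of Theorems 3.1 and 3.2

Fix a scale $\ell\le\delta_n$. Let $\Omega_\ell$ be the event that the selected template is good and has scale $\ell$. This event, and the selected template on it, are $\mathcal G_{\lceil n\ell\rceil}$-measurable. We write $\mathbb E_\ell(\cdot)=\mathbb E(\,\cdot\,1_{\Omega_\ell})$.

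*Step 1.* Let $t_m$ be the starting time of the $m$th group. On $\Omega_\ell$ we decompose its local estimator as
$$\eta_m=\sigma_{t_m}^2+\beta_m+\mu_m,\qquad\mu_m=\eta_m-\mathbb E(\eta_m\mid\mathcal G_{nt_m}).$$
The $\mu_m$ are martingale differences bounded by $16L^4$. Lemma 5.7 gives
$$\mathbb E_\ell|\beta_m|\le K\ell/L,\qquad\mathbb E_\ell\beta_m^2\le K\ell L^3.\tag{5.7}$$

Let $[s_j,s_j+w]$ be the $j$th window, and put $v_j=\sigma_{s_j}^2$. The window contains $1/\ell$ groups, and $w\le5\ell$. Hence (5.7) and (H) yield
$$\mathbb E_\ell(\widehat v_j-v_j)^2\le K\ell L^8,\qquad\sup_{s_j\le t\le s_j+w}\mathbb E(\sigma_t^2-v_j)^2\le K\ell.\tag{5.8}$$

*Step 2.* The windows cover $[0,1]$ except for a set of length at most $K\ell$, which contributes at most $K\ell$ to $V$. On each window we expand $F$ around $v_j$. By (5.8), the remainders contribute at most $K\ell L^8$ to $\mathbb E_\ell|\widehat V_n-V|$. They vanish when $F$ is linear.

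The first-order terms add up to
$$\sum_jF'(v_j)\sum_{m\in\text{window }j}\Big(5\tau\mu_m+5\tau\beta_m+\int_{t_m}^{t_m+5\tau}(\sigma_{t_m}^2-\sigma_t^2)\,dt\Big).$$
The factor $F'(v_j)$ is bounded and known at the start of window $j$. So the terms in $\mu_m$ form a martingale, whose $L^2$ norm is at most $KL^4\sqrt\tau\le K\ell$. The terms in $\beta_m$ contribute at most $K\ell$, by (5.7). The integrals contribute at most $K\sqrt\tau\le K\ell$, by (H). We have shown that
$$\mathbb E_\ell|\widehat V_n-V|\le K\ell L^8,\tag{5.9}$$
and that the factor $L^8$ can be omitted when $F$ is linear.

*Step 3.* We sum (5.9) over the scales $\ell\le\delta_n$, which gives a geometric series. By Proposition 5.5, the complement of $\bigcup_\ell\Omega_\ell$ has probability at most $K\delta_nL^{-6}$. On this complement, $|\widehat V_n-V|\le KL^8$ in general, and $|\widehat V_n-V|\le KL^4$ when $F$ is linear. Theorem 3.1 follows.

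By (5.9) and Markov's inequality,
$$\mathbb P\big(\Omega_\ell\cap\{|\widehat V_n-V|>\ell L^{10}\}\big)\le KL^{-2}.$$
There are at most $L$ scales, so Theorem 3.2 follows from Proposition 5.5. ∎

### 5.7. Proof of Theorem 4.1

Let $\mathbb P_v$ be the law of the observations when $X=\sqrt v\,W$. We prove that, with a universal constant $K$,
$$h(\mathbb P_1,\mathbb P_{1+\delta})\le K\delta\,\Sigma_n,\qquad0<\delta\le1.\tag{5.10}$$
We may assume that $\nu$ has a density. Indeed, the modulus $\omega$ of $\nu_\epsilon$ is at most that of $\nu$, and we can let $\epsilon\to0$ by lower semicontinuity. We may also give the statistician the observations up to the index $2^m$, where $m=\lceil\log_2n\rceil$.

*Step 1.* Lévy's midpoint construction gives
$$X_{i/n}=\sum_{k=0}^m\sum_jg_{kj}\,e_{kj}(i),\qquad1\le i\le2^m,$$
where the $g_{kj}$ are i.i.d. $\mathcal N(0,v)$. Level $0$ consists of one linear function, and level $k\ge1$ of $2^{k-1}$ tent functions. The functions of level $k$ are bounded by $2\cdot2^{-k/2}$. Their supports $I_{kj}$ are disjoint in $j$, so $\sum_j|I_{kj}|\le2n$.

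Let $\mathbb Q_k$ be the law of the observations when the coefficients of the levels below $k$ have variance $1+\delta$ and all the others have variance $1$. Then $\mathbb Q_0=\mathbb P_1$ and $\mathbb Q_{m+1}=\mathbb P_{1+\delta}$.

*Step 2.* We compare $\mathbb Q_k$ and $\mathbb Q_{k+1}$. By convexity, we may condition on the coefficients of all other levels and subtract their contribution. The observations in the different sets $I_{kj}$ are then independent, and the remaining observations are pure noise.

On $I=I_{kj}$, the two laws are the mixtures of
$$P_g=\bigotimes_{i\in I}\nu^{\,g\,e_{kj}(i)}$$
with respect to $\pi_0=\mathcal N(0,1)$ and $\pi_1=\mathcal N(0,1+\delta)$. Call their densities $p^0$ and $p^1$. Put $\pi=(\pi_0+\pi_1)/2$ and $\lambda=d(\pi_1-\pi_0)/d\pi$. Then $\lambda$ has mean zero under $\pi$, and
$$|\lambda(g)|\le\Big|\log\frac{d\pi_1}{d\pi_0}(g)\Big|\le\delta(1+g^2).$$
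By subadditivity and (5.1),
$$h(P_g,P_{g'})^2\le\min\Big(2,\ |I|\,(1+2|g-g'|)^2\,\omega(2^{-k/2})^2\Big).$$
Lemma 5.1 now yields
$$\int\big(\sqrt{p^1}-\sqrt{p^0}\big)^2\le\int\frac{(p^1-p^0)^2}{p^1+p^0}\le K\delta^2\min\big(1,\ |I|\,\omega(2^{-k/2})^2\big).$$
Summing over $j$, we obtain
$$h(\mathbb Q_k,\mathbb Q_{k+1})^2\le K\delta^2\min\big(2^k,\ n\,\omega(2^{-k/2})^2\big).$$
The triangle inequality gives (5.10).

*Step 3.* Take $\delta=c/(1+\Sigma_n)$, with $c$ small. The total variation distance between $\mathbb P_1$ and $\mathbb P_{1+\delta}$ is then at most $1/2$. Moreover, $|F(1+\delta)-F(1)|\ge|F'(1)|\delta/2$. Le Cam's two-point inequality gives the result. ∎

### 5.8. Proof of Theorem 4.2

Splitting the sum $\Sigma_n$ according to whether $2^{-k/2}>\ell$ or not, we get for every $\ell\in(0,1]$
$$1+\Sigma_n\le K\big(\ell^{-1}+L\sqrt n\,\omega(\ell)\big).\tag{5.11}$$

(a) We first show that, for some constant $K$ and infinitely many $j$,
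$$\omega(2^{-j})\le Kj^2\sqrt{\psi(2^{-j})}.\tag{5.12}$$
Put $u_j=j^4\psi(2^{-j})$. If $u_j$ does not tend to $0$, then (5.12) follows from $\omega\le\sqrt2$. If $u_j\to0$, there are infinitely many $j$ such that $u_i\le u_j$ for all $i\ge j$. For these $j$, Lemma 2.1(a) gives
$$\omega(2^{-j})\le2\sqrt{u_j}\sum_{i\ge j}i^{-2}\le4j\sqrt{\psi(2^{-j})}.$$

Let $\ell=2^{-j}$ satisfy (5.12), and let $n\ge3$ be the smallest integer with $n\ell^2\psi(\ell)\ge(\log n)^{20}$. Then $\delta_n\le\ell$ and $n\ell^2\psi(\ell)\le2L^{20}$. Since $\psi\le1$, we have $n\ge4^j$. Hence $j\le KL$, and $n\to\infty$ with $j$. By (5.11) and (5.12),
$$1+\Sigma_n\le KL^{13}/\ell\le KL^{13}/\delta_n,$$
and Theorem 4.1 gives (4.1).

(b) Take $\ell=\delta_n/2$, so that $n\ell^2\psi(\ell)<L^{20}$. Then (5.11) gives $1+\Sigma_n\le KL^{11}/\delta_n$ for all large $n$.

(c) If $\alpha=0$, we use $\Sigma_n\le\sum_k2^{k/2}\le K\sqrt n$. If $\alpha>0$, Lemma 2.1(a) gives $\omega(\ell)\le K\ell^{\alpha/2}$. Both parts of the sum $\Sigma_n$ are then bounded by geometric series, and
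$$\Sigma_n\le K\big(\ell^{-1}+\sqrt n\,\ell^{\alpha/2}\big).$$
It remains to take $\ell=n^{-1/(2+\alpha)}$. ∎
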